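\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bb}{\mathfrak b}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\vv}{\brak{v}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\fin}{f_{\rm in}}
\newcommand{\Q}{{\rm Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[An energy-critical obstruction to blowup]{An energy-critical obstruction to blowup for the Landau and Boltzmann equations}
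\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an \emph{a priori} estimate for the space-inhomogeneous Landau and Boltzmann equations in three dimensions. Golding, Henderson, and Silvestre showed that pointwise decay in velocity persists while $\vv^{3+\gamma}f$ belongs to $L^1_tL^\infty_{x,v}$. We show that on the whole space, for $-2\le\gamma\le1$ and data with finite moments, it is enough that $\vv^{(1+3\gamma)/2}f$ be bounded. This weight is critical with respect to the energy, and no smallness is needed. All intermediate conditions work as well. We obtain smaller gains on the torus and for $\gamma<-2$.

In particular, for every $\gamma\le-1/3$, a solution on $\R^3$ of the Landau or non-cutoff Boltzmann equation with finite moments can be continued as long as it is bounded. Such a criterion was previously available only for the Coulomb potential.
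\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
We study nonnegative solutions of
\begin{equation}\label{e.kinetic}
(\partial_t+v\cdot\nabla_x)f=\Q(f,f),\qquad (t,x,v)\in[0,T]\times\Omega\times\R^3,
\end{equation}
where $\Omega$ is $\R^3$ or $\T^3$ and $\Q$ is a Landau or Boltzmann operator with homogeneity $\gamma$. In the physical range $\gamma\le 1$, it is unknown whether large smooth solutions stay smooth. Continuation criteria describe what a singularity would have to look like. Most of them assume at least a bound on the mass density \cite{HST1,IS,SS,HJKLP}.

For very hard potentials, singularities do form \cite{BCGJVY,JSWZZ}. In the Landau example of Bedrossian et al.\ \cite{BCGJVY}, where $\gamma>\sqrt3$, the function $f$ stays bounded, while the mass density diverges because $f$ spreads to larger and larger velocities. This raises a basic question: for which $\gamma$ does a bound on $f$ alone prevent blowup?

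Golding and Henderson \cite{GH1} proved that it does for the Coulomb potential $\gamma=-3$. With Silvestre \cite[Theorem 1.1]{GHS}, they then obtained, for general collision operators and large $m$, the estimate
\begin{equation}\label{e.GHS}
\|f(t)\|_{L^\infty_m}\le\|\fin\|_{L^\infty_m}\exp\Big(C\int_0^t\|f(t')\|_{L^\infty_{3+\gamma}}\dd t'\Big).
\end{equation}
For $\gamma>-3$ this requires a positive weight; see also the discussion in \cite{GH2}. The barrier argument behind \eqref{e.GHS} makes no use of transport in $x$ or of the conservation of total energy. In this paper we use both, and we lower the weight to the value predicted by the scaling of the energy.

\subsection{Main results}

\subsubsection{The mathematical setting}
Let $\Pi(u)$ be the orthogonal projection onto $u^\perp$. For $\gamma\in[-3,1]$, the Landau operator is
\[
\Q(f,g)=\bar a:D^2g+\bar c\,g,\qquad \bar a=\big(|\cdot|^{\gamma+2}\Pi\big)*f,\qquad \bar c=-\partial_{ij}\bar a_{ij}.
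\]
Thus $\bar c=2(3+\gamma)|\cdot|^\gamma*f$ if $\gamma>-3$, and $\bar c=8\pi f$ if $\gamma=-3$. For $\gamma\in(-3,1]$, the Boltzmann operator is
\[
\Q(f,g)(v)=\int_{\R^3}\int_{\Sp^2}|v-w|^\gamma b(\theta)\big[f(w')g(v')-f(w)g(v)\big]\dd\sigma\dd w,
\qquad v',w'=\frac{v+w}2\pm\frac{|v-w|}2\sigma,
\]
where $\theta$ is the angle between $\sigma$ and $v-w$. After the usual symmetrization, $b\ge0$ is supported in $[0,\pi/2]$. We always assume
\begin{equation}\label{e.b}
0<\int_{\Sp^2}\sin^2(\theta/2)\,b(\theta)\dd\sigma<\infty .
\end{equation}
We call the operator \emph{cutoff} if $b\in L^q(\Sp^2)$ for some $q>1$. We call it \emph{non-cutoff} if $b(\theta)\ge c\,\theta^{-2-2s}$ near $\theta=0$ for some $c>0$ and $s\in(0,1)$. These classes contain hard spheres and the inverse power laws.

\subsubsection{The a priori estimate}
Put $\bar\gamma=\max(\gamma,-2)$ and
\begin{equation}\label{e.kappa}
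\kappa=\begin{cases}
(1+3\gamma)/2&\text{if }\Omega=\R^3\text{ and }\gamma\ge-2,\\
-2&\text{if }\Omega=\R^3\text{ and }\gamma<-2,\\
2+3\bar\gamma/2&\text{if }\Omega=\T^3.
\end{cases}
\end{equation}
In all cases $\kappa<3+\gamma$. We refer to the first line as the \emph{critical case}. The norms below are defined in Section \ref{ss.notation}, and solutions in Section \ref{ss.solution}.

\begin{theorem}\label{t.main}
Let $\Q$ be the Landau operator or a cutoff or non-cutoff Boltzmann operator. There is $k_0$, depending only on $\Q$, with the following property. Let $m\ge k_0+7$ and $A\ge0$, let $f$ solve \eqref{e.kinetic} with $\fin\in L^1_{k_0}\cap L^\infty_m$, and set
\begin{equation}\label{e.lambda}
\lambda(t)=\big\|\big(f(t)-A\vv^{-\kappa}\big)_+\big\|_{L^\infty_{3+\gamma}},\qquad \Lambda=\int_0^T\lambda(t)\dd t .
\end{equation}
Then
\[
\sup_{0\le t\le T}\|f(t)\|_{L^\infty_m}\le C,
\]
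where $C$ depends only on $\Q$, $m$, and upper bounds for $T$, $A$, $\Lambda$, $\|\fin\|_{L^1_{k_0}}$, and $\|\fin\|_{L^\infty_m}$.
\end{theorem}

For $A=0$, the number $\Lambda$ is the control quantity in \eqref{e.GHS}. The theorem says that the part of $f$ below an arbitrarily large multiple of $\vv^{-\kappa}$ can be left out of it. On the torus the hypothesis $\fin\in L^1_{k_0}$ is automatic. We deduce a scale of conditions of Prodi--Serrin type.

\begin{corollary}\label{c.Lp}
Let $1\le p\le\infty$ and $\kappa_p=\kappa+(3+\gamma-\kappa)/p$. In Theorem \ref{t.main}, the bounds on $A$ and $\Lambda$ may be replaced by a bound on $\|f\|_{L^p([0,T];L^\infty_{\kappa_p})}$. In the critical case,
\[
\kappa_p=\frac{1+3\gamma}2+\frac{5-\gamma}{2p}.
\]
\end{corollary}

The case $p=1$ is the condition of \cite{GHS}. The case $p=\infty$ is analogous to the $L^\infty_tL^3_x$ criterion for the Navier--Stokes equations \cite{ESS}. For hard spheres on $\R^3$, it asks for a bound on $\vv^2f$ in place of $\vv^4f$, which is too little decay to bound the mass density directly.

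\medskip
\noindent\textbf{Idea of the proof.}
\smallskip

We first propagate moments integrated in $x$. By an inequality of Povzner type \cite{Povzner}, only collisions between particles of comparable speed can increase them. We count these collisions by applying Serre's compensated integrability \cite{Serre} to one dyadic shell of velocities at a time. Serre's inequality was recently used by Wang \cite{Wang} to estimate the density and propagate moments for the Vlasov--Poisson system. Here the localization in $v$ creates errors, which the good term in the Povzner inequality absorbs if the shell carries little energy.

In the critical case we must therefore show that energy cannot escape to infinite velocity. Roughly, a fixed amount of energy at higher and higher speed is carried by fewer and fewer particles, and the particles left behind retain some of that energy. We make this precise with concave, nearly logarithmic moments. The strategy is modeled on the exclusion of frequency cascades for critical Schr\"odinger equations \cite{CKSTT,KV,Dodson}.

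Next we turn moments into pointwise decay. With cutoff, we iterate Duhamel's formula twice, as in \cite{Guo}. Otherwise we use De Giorgi's method (see \cite{GIMV} for its kinetic form). No lower bound on the density is available, so the diffusion may degenerate. However, where it degenerates the source term is negligible too, and Serre's inequality supplies the gain of integrability. The contact estimate of \cite{GHS} then closes the argument.

\subsubsection{The continuation criterion}
For soft potentials, the known local theory applies.

\begin{theorem}\label{t.continuation}
Let $\gamma<0$, and let $\Q$ be the Landau operator or a Boltzmann operator with $b(\theta)\approx\theta^{-2-2s}$, $s\in(0,1)$. Let $\fin\ge0$ be continuous and belong to $L^1_m\cap L^\infty_m$ with $m$ sufficiently large. Let $f$ be a solution as in Theorem \ref{t.local}, with maximal time of existence $T^*<\infty$. Then
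\[
\|f\|_{L^p([0,T^*);L^\infty_{\kappa_p})}=\infty\qquad\text{for every }p\in[1,\infty].
\]
In particular, $f$ is unbounded if $\Omega=\R^3$ and $\gamma\le-1/3$, or if $\Omega=\T^3$ and $\gamma\le-4/3$.
\end{theorem}

\subsection{Organization}
Section \ref{s.Euler} discusses scaling, hydrodynamic implosions, and the limits of our results. Section \ref{s.prelim} collects known facts. In Section \ref{s.upper} we reduce Theorem \ref{t.main} to two propositions. The first, on moments, is proved in Sections \ref{s.shells} and \ref{s.moments}. The second, on pointwise decay, is proved in Section \ref{s.pointwise}. Section \ref{s.continuation} contains the proofs of Corollary \ref{c.Lp} and Theorem \ref{t.continuation}.

\subsection{Notation and terminology}\label{ss.notation}
We write $\vv=(1+|v|^2)^{1/2}$, $\hat v=v/|v|$, and $\|f\|_{L^p_k}=\|\vv^kf\|_{L^p(\Omega\times\R^3)}$ for $k\in\R$. A double integral of $f(t)$ with no variables shown is taken in $(x,v)$. A \emph{dyadic} number is an element of $\{1,2,4,\dots\}$, and sums over $r$, $R$, $R'$ run over dyadic numbers. We fix a smooth $\chi\colon\R^3\to[0,1]$, equal to $1$ on $B_1$ and supported in $B_2$, and put $\chi_r=\chi(\cdot/r)$. Unless stated otherwise, constants depend only on $\Q$ and on the exponents of the weights.

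\section{Relationship to Euler blowup scenarios}\label{s.Euler}

On $\R^3$, equation \eqref{e.kinetic} is invariant under
\[
f\longmapsto\mu^kf\big(\mu^{k-3-\gamma}t,\ \mu^{k-2-\gamma}x,\ \mu v\big),\qquad \mu>0,\quad k\in\R .
\]
This map multiplies the total energy by $\mu^{1+3\gamma-2k}$, so it preserves the energy exactly when $k=(1+3\gamma)/2$. For that $k$, it also preserves the $L^p_tL^\infty_{x,v}$ norm of $|v|^{k+(5-\gamma)/(2p)}f$ for every $p$. In this sense all the conditions of Corollary \ref{c.Lp} are energy-critical in the critical case.

A hydrodynamic implosion is a singular solution whose leading part is the local Maxwellian of an imploding Euler flow. As explained in \cite[Section 2]{GHS}, this Maxwellian is bounded, by the maximum principle for the specific entropy. It is argued there that radial, approximately self-similar implosions with locally finite mass and energy cannot be lifted to \eqref{e.kinetic} when $\gamma<-1/3$. Unbounded profiles and singularities that are not self-similar are left open. For solutions on $\R^3$ with finite moments, Theorem \ref{t.continuation} excludes \emph{every} singularity with bounded $f$, whatever its form, in the same range and at $\gamma=-1/3$.

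We do not prove that $\kappa$ is optimal. In particular, we do not decide whether bounded solutions can blow up for $-1/3<\gamma\le1$, where the problem is supercritical. On the torus and for $\gamma<-2$, our exponent is larger than the one given by scaling. Finally, \eqref{e.GHS} has an explicit right-hand side and holds in all dimensions, for all kernels satisfying \eqref{e.b}, and for infinite mass. Theorem \ref{t.main} does not have these features.

\section{Preliminaries}\label{s.prelim}

\subsection{Rewriting the collision operators}

\subsubsection{The weak form}
Let $u=v-w$ and $\tau=\sin(\theta/2)$, so that $\tau^2\le1/2$. Let $\cA_\theta\phi(v,w)$ be the mean of $\phi(v')+\phi(w')-\phi(v)-\phi(w)$ over the circle of those $\sigma$ that make the angle $\theta$ with $u$. Both operators have the weak form
\begin{equation}\label{e.weak}
\brak{\Q(f,f),\phi}=\iint_{|w|\le|v|}|u|^\gamma f(v)f(w)\,\cA\phi(v,w)\dd v\dd w .
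\end{equation}
For Boltzmann, $\cA\phi=\int\tau^{-2}\cA_\theta\phi\dd\nu(\theta)$, where $\dd\nu=2\pi\tau^2b(\theta)\sin\theta\dd\theta$ has finite mass $|\nu|>0$. For Landau,
\[
\cA\phi=|u|^2\Pi(u):\big(D^2\phi(v)+D^2\phi(w)\big)-4u\cdot\big(\nabla\phi(v)-\nabla\phi(w)\big)=4\lim_{\theta\to0}\tau^{-2}\cA_\theta\phi .
\]
So a bound on $\tau^{-2}\cA_\theta\phi$ that is uniform in $\theta$ gives a bound on $\cA\phi$ in both cases. Note that $\cA_\theta$ annihilates $1$, $v$, and $|v|^2$.

Let $\mathcal B$ be the closed ball with diameter $[v,w]$. Its points satisfy $|\xi|^2\le|v|^2+|w|^2$. The vector $v'-v=w-w'$ has length $\tau|u|$ and mean $-\tau^2u$. By Taylor's formula,
\begin{equation}\label{e.Taylor}
|\cA_\theta\phi|\le2\tau^2|u|^2\sup_{\mathcal B}|D^2\phi| .
\end{equation}
For radial weights, put $X=\vv^2$ and $Y=\brak w^2$. With a suitable azimuthal angle $\varphi$,
\begin{equation}\label{e.exchange}
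\begin{gathered}
\brak{v'}^2=\bar X+\beta\cos\varphi,\qquad\brak{w'}^2=\bar Y-\beta\cos\varphi,\qquad \beta=2\tau\sqrt{1-\tau^2}\,|v\times w|,\\
\bar X=(1-\tau^2)X+\tau^2Y,\qquad\bar Y=\tau^2X+(1-\tau^2)Y.
\end{gathered}
\end{equation}

\subsubsection{The Carleman form}
We use the following facts from \cite{ADVW,Silvestre}. For $a>-3$,
\begin{equation}\label{e.regular}
\iint|u|^ab(\theta)f(w')\dd\sigma\dd w=\big(|\cdot|^a*f\big)(v)\int_{\Sp^2}b(\theta)\cos^{-3-a}(\theta/2)\dd\sigma .
\end{equation}
This gives the cancellation identity $\iint|u|^\gamma b\,(f(w')-f(w))\dd\sigma\dd w=C_b\,|\cdot|^\gamma*f$, with $0\le C_b\lesssim|\nu|$. Moreover, $\iint|u|^\gamma b\,f(w')g(v')\dd\sigma\dd w=\int\cK(v,v')g(v')\dd v'$, where
\begin{equation}\label{e.kernel}
\cK(v,v+h)=\frac4{|h|}\int_{z\perp h}f(v+z)\,(|h|^2+|z|^2)^{\frac{\gamma-1}2}\,b(\theta)\dd z,\qquad\tau^2=\frac{|h|^2}{|h|^2+|z|^2}.
\end{equation}
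This formula does not need the restriction $\theta\le\pi/2$. Hence
\[
\Q(f,g)(v)={\rm p.v.}\!\int\cK(v,v')\big(g(v')-g(v)\big)\dd v'+C_b\big(|\cdot|^\gamma*f\big)g(v).
\]
The kernel is even in $h$, and $\int|h|^2\cK\dd h\lesssim|\cdot|^{\gamma+2}*f$ by \eqref{e.regular}. Therefore
\begin{equation}\label{e.QC2}
|\Q(f,g)|\lesssim\|g\|_{C^2}\big(|\cdot|^\gamma+|\cdot|^{\gamma+2}\big)*f .
\end{equation}

\subsection{Known results}

\begin{theorem}[Serre]\label{t.Serre}
Let $\mathbb A\in L^1(\R^4)$ take values in the symmetric positive semidefinite $4\times4$ matrices, and suppose its row-wise divergence is a finite measure, of total variation $\|{\rm Div}\,\mathbb A\|$. Then $\int(\det\mathbb A)^{1/3}\le C\|{\rm Div}\,\mathbb A\|^{4/3}$.
\end{theorem}

This is \cite[Theorem 2.3]{Serre} for smooth compactly supported tensors. The general case follows by truncation, mollification, and Fatou's lemma.

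For $n>0$, let $\bb_n$ be a smooth, positive, radially nonincreasing function with $\bb_n(v)\le|v|^{-n}$, and with equality for $|v|\ge1/2$. Then $\bb_n\approx\vv^{-n}$.

\begin{lemma}[{\cite[Lemma 4.1]{GHS}}]\label{l.contact}
There is $m_0=m_0(\Q)$ such that the following holds for $n>m_0$ and $H>0$. If $f\in C^2(\R^3)$, $0\le f\le H\bb_n$, and $f(v_0)=H\bb_n(v_0)$, then $\Q(f,f)(v_0)\le Cf(v_0)^2\brak{v_0}^{3+\gamma}$, with $C=C(n,\Q)$.
\end{lemma}

The local theory below is due to Henderson, Snelson, and Tarfulea \cite{HST2,HST3,HST4}; see also \cite[Theorems 3.1 and 3.2]{GHS}. We use it only for Theorem \ref{t.continuation}.

\begin{theorem}\label{t.local}
Let $\Q$ be as in Theorem \ref{t.continuation}. There is $m_*$ such that, for $m\ge m_*$, every continuous nonnegative $\fin\in L^\infty_m$ generates a classical solution that is locally bounded in time with values in $L^\infty_m$. The solution can be continued as long as its $L^\infty_{m_*}$ norm stays bounded.
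\end{theorem}

\subsection{Notion of solution}\label{ss.solution}
A solution is a continuous $f\ge0$ on $[0,T]\times\Omega\times\R^3$ such that, for $t>0$, the functions $(\partial_t+v\cdot\nabla_x)f$ and $D_v^2f$ are continuous and \eqref{e.kinetic} holds. As in \cite{GHS}, we assume that $f\in L^\infty([0,T];L^\infty_{m'})$ for some $m'>m$. This norm does not enter our estimates. By truncation in $v$, the identity
\begin{equation}\label{e.local}
\partial_t\int f\phi\dd v+\nabla_x\cdot\int vf\phi\dd v=\brak{\Q(f,f),\phi}
\end{equation}
holds in distributions for all the weights $\phi$ used below.

\section{Propagation of upper bounds}\label{s.upper}

Theorem \ref{t.main} rests on two propositions. The first holds for every kernel satisfying \eqref{e.b}.

\begin{proposition}\label{p.moments}
Let $k\ge4$ be even, $m\ge k+9$, and $\fin\in L^1_{k+2}$. Then $\sup_{t\le T}\|f(t)\|_{L^1_k}$ is bounded in terms of $\Q$, $k$, and upper bounds for $T$, $A$, $\Lambda$, and $\|\fin\|_{L^1_k}$.
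\end{proposition}

The second says that a tail which is very small in $L^1$ is small pointwise, with only polynomial losses.

\begin{proposition}\label{p.tail}
Let $\Q$ be as in Theorem \ref{t.main}, and let $f$ be as in Proposition \ref{p.moments}. There are $N,K_0\ge2$, depending only on $\Q$, with the following property. Suppose that $K\ge\max(K_0,T)$, $R\ge1$, and
\begin{equation}\label{e.tailhyp}
f\le K\vv^{-10},\qquad\sup_{t\le T}\iint_{|v|\ge R}f(t)\le K^{-N}.
\end{equation}
If $\fin\le K^{-N}$ for $|v|\ge R$, then $f\le1/K$ for $|v|\ge2R$.
\end{proposition}

We also need a variant of the comparison argument in \cite[Section 4]{GHS}.

\begin{lemma}\label{l.comparison}
Let $m_0<n\le m$ and $H_0>\sup\fin/\bb_n$. Let $g(t,x,v)\ge0$ be continuous, and suppose that $\vv^{3+\gamma}f\le g$ wherever $f\ge H_0\bb_n$. Then
\[
f\le H_0\exp\Big(C\int_0^T\|g(t)\|_{L^\infty}\dd t\Big)\bb_n .
\]
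\end{lemma}

\begin{proof}
Since $m'>n$, there is $V$ such that $f<H_0\bb_n$ for $|v|>V$. Fix $\eps>0$. The points $(x,v)$ at which $f\ge H_0e^{\eps\brak x}\bb_n$ at some time lie in a compact set. (On the torus, omit $\brak x$.) Let $\bar g(t)$ be the maximum of $g(t)$ on this set, and compare $f$ with
\[
H_0\exp\Big(\eps\brak x+\eps(V+1)t+C\int_0^t\bar g\Big)\bb_n(v),
\]
where $C$ is the constant of Lemma \ref{l.contact}. At a first contact point, $(\partial_t+v\cdot\nabla_x)f\ge(\eps+C\bar g)f$, whereas Lemma \ref{l.contact} gives $\Q(f,f)\le C\bar gf$. So there is no contact point. Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Here constants may depend on all the quantities listed in the theorem. Put $n=\max(m_0,10)+1$, fix an even $k>(2n+7)N$, and let $k_0=k+2$. Define
\[
H=\sup_{t,x,v}f/\bb_n<\infty,\qquad R_*=H^{1/(2n+6)} .
\]
We claim that $H\le C$, and we may suppose that $H$ is large.

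Let $R\ge R_*$ and $K=R^{2n+7}\ge HR$. By Proposition \ref{p.moments}, $\iint_{|v|\ge R}f(t)\le CR^{-k}\le K^{-N}$. Similarly, $\fin\le CR^{-m}\le K^{-N}$ for $|v|\ge R$. So Proposition \ref{p.tail} applies, and $f\le R^{-2n-7}<\bb_n$ on $\{|v|=2R\}$. This shows that $f<\bb_n$ for $|v|\ge2R_*$.

For $|v|\le2R_*$, since $\kappa\ge-3$,
\[
A\vv^{-\kappa}\le CR_*^{n+3}\bb_n=CH^{1/2}\bb_n .
\]
Take $H_0=C_1H^{1/2}$ with $C_1$ large. Wherever $f\ge H_0\bb_n$, we then have $f\le2(f-A\vv^{-\kappa})_+$. Lemma \ref{l.comparison} with $g=2\vv^{3+\gamma}(f-A\vv^{-\kappa})_+$ gives $H\le C_1H^{1/2}e^{C\Lambda}$, which proves the claim.

In particular, $\vv^{3+\gamma}f\le C$. We conclude by Lemma \ref{l.comparison} with $n=m$ and $g=\vv^{3+\gamma}f$.
\end{proof}

\section{Collisions between comparable velocities}\label{s.shells}

\subsection{Convex and concave weights}
For $0<\alpha\le1/8$, define
\[
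\phi_\alpha(v)=\frac{\vv^{2\alpha}-1}\alpha,\qquad\phi_{\alpha,r}=\phi_\alpha(\cdot/r),\qquad\omega_\alpha(y)=\min(y^4,y^{2\alpha}).
\]
Since $\phi_\alpha$ increases with $\alpha$,
\begin{equation}\label{e.phi}
|v|^2-|v|^4\le\log(1+|v|^2)\le\phi_\alpha(v)\le\min(|v|^2,2|v|).
\end{equation}
The next lemma says that collisions with a much slower particle have a sign. Part (a) is a standard Povzner inequality. In part (b), the dependence on $\alpha$ is important.

\begin{lemma}\label{l.Povzner}
Let $|w|\le|v|$.
\begin{enumerate}
\item[(a)] For even $k\ge4$, there are $c,C,\delta>0$ such that
\[
\cA\brak\cdot^k\le|u|^2\vv^{k-2}\big(-c+C\one_{\brak w\ge\delta\vv}\big).
\]
\item[(b)] There are $\alpha_0\in(0,1/8]$ and $c_0,c,C>0$, depending only on $\Q$, such that for $0<\alpha\le\alpha_0$ and $\zeta\in\{\chi,v_1\chi,v_2\chi,v_3\chi\}$,
\[
\cA\phi_\alpha\ge c|\cA\zeta|-C\frac{|u|^2}{|v|^2}\,\omega_\alpha(|v|)\,\one_{|w|\ge c_0\sqrt\alpha\,|v|}.
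\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{e.Taylor}, we only need to consider $Y\le\delta^2X$. Put $j=k/2\ge2$. The expression $\bar X^j+\bar Y^j$ is convex in $\tau^2\in[0,1/2]$, so
\[
\bar X^j+\bar Y^j-X^j-Y^j\le2\tau^2\big(2^{1-j}(X+Y)^j-X^j\big)\le\tau^2X^j\big((1+\delta^2)^j-2\big).
\]
After averaging in $\varphi$, the terms with $\beta$ in \eqref{e.exchange} add at most $C\beta^2X^{j-2}\le C\delta^2\tau^2X^j$. Hence $\cA_\theta\brak\cdot^k\le-\tau^2X^j/2$ for small $\delta$. This suffices because $|u|^2\le4X$.

(b) Write $\phi=\phi_\alpha$, $\omega=\omega_\alpha(|v|)$, and $\delta=c_0\sqrt\alpha$. It is enough to prove
\begin{align}
\cA\phi&\ge c|\cA\zeta|-C|u|^2|v|^{-2}\omega&&\text{for }|w|\le|v|,\label{e.claim1}\\
\cA\phi&\ge c\,\omega&&\text{for }|w|\le\delta|v|,\label{e.claim2}
\end{align}
since together they give $|\cA\zeta|\lesssim\cA\phi$ for $|w|\le\delta|v|$.

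\smallskip\noindent\textbf{Step 1: proof of \eqref{e.claim1}.}
In three cases this follows from \eqref{e.Taylor}. If $|v|\le1/2$, then on $\mathcal B$ the function $\zeta$ is affine and $|D^2(\phi-|\cdot|^2)|\lesssim|v|^2$. If $1/2\le|v|\le8$, then $D^2\phi$ and $D^2\zeta$ are bounded. If $|v|\ge8$ and $|u|\le|v|/2$, then on $\mathcal B$ we have $\zeta=0$ and $|D^2\phi|\lesssim|v|^{2\alpha-2}$.

In the remaining case, $\ell=|u|/2\ge|v|/4\ge2$. Put $\xi=\frac{v+w}2+\ell\sigma$ and $P=\brak\xi^2$. The spherical Laplacian of $\sigma\mapsto\phi(\xi)$ is
\begin{equation}\label{e.Laplacian}
\begin{split}
\Delta_\sigma\phi&=\ell^2\,\Pi(\sigma):D^2\phi(\xi)-2\ell\,\sigma\cdot\nabla\phi(\xi)\\
&=P^\alpha\Big[\frac{4\alpha\ell^2}P+4(1-\alpha)\ell^2\frac{1+(\xi\cdot\sigma)^2}{P^2}-\frac{4\ell\,\xi\cdot\sigma}P\Big]
\ge P^\alpha\Big[\frac{4\alpha\ell^2}P+\frac{2\ell^2}{P^2}-2\Big].
\end{split}
\end{equation}
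Also $|\Delta_\sigma\zeta|\lesssim\ell^2\one_{|\xi|\le2}$. So, for small $c$, we have $\Delta_\sigma(\phi\pm c\zeta)\ge-M$ with $M=C|v|^{2\alpha}$.

If $\theta$ denotes the distance to a point of $\Sp^2$, then $-\log\cos^2(\theta/2)$ has Laplacian $1$ for $\theta<\pi$. Adding $M$ times this function to $\phi\pm c\zeta$ gives a subharmonic function. The mean value inequality on the circles centered at $\hat u$ and $-\hat u$ yields
\[
\cA_\theta(\phi\pm c\zeta)\ge2M\log(1-\tau^2)\ge-4M\tau^2,
\]
and \eqref{e.claim1} follows.

\smallskip\noindent\textbf{Step 2: proof of \eqref{e.claim2} for $|v|\ge V$, with $V$ large.}
For Landau, $\cA\phi$ is four times the sum of the values of $\Delta_\sigma\phi$ at $\pm\hat u$. Since $\ell^2\approx X$, \eqref{e.Laplacian} gives
\[
\cA\phi\ge X^\alpha\big[c\,(X/Y)^{1-\alpha}(\alpha+Y^{-1})-16\big].
\]
Now $Y\le1+\delta^2X$, so either $Y\le2$ or $X/Y\ge(2c_0^2\alpha)^{-1}$. As $\alpha^\alpha\ge1/2$, in both cases the bracket exceeds $1$ if $V$ is large and $c_0$ is small.

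For Boltzmann, write $\bar Y=p^2+q^2$ with $p=\tau\sqrt X$ and $q=\sqrt{(1-\tau^2)Y}$. Then $\beta\le2pq$. The mean of $\log(\bar Y-\beta\cos\varphi)$ decreases with $\beta$, and it equals $2\log\max(p,q)$ when $\beta=2pq$. By Jensen's inequality, the mean of $\brak{w'}^{2\alpha}$ is at least $\max(p,q)^{2\alpha}$. In the same way, the mean of $\brak{v'}^{2\alpha}$ is at least $(1-\tau^2)^\alpha X^\alpha$. Since $1-(1-\tau^2)^\alpha\le2\alpha\tau^2$,
\[
\tau^{-2}\cA_\theta\phi\ge X^\alpha\Big[\alpha^{-1}\big(\tau^{2\alpha}-(Y/X)^\alpha\big)_+-4\Big].
\]
Choose $\tau_0>0$ with $\nu(\{\tau\ge\tau_0\})\ge|\nu|/2$, and put $y_0=e^{-11}\tau_0^2$. Choose $\alpha_0$ so that $\alpha^{-1}(\tau_0^{2\alpha}-y_0^\alpha)\ge10$ for $\alpha\le\alpha_0$. If $V^{-2}+c_0^2\le y_0$, then $Y/X\le y_0$, and hence $\cA\phi\ge|\nu|X^\alpha$.

\smallskip\noindent\textbf{Step 3: proof of \eqref{e.claim2} for $|v|\le V$.}
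On $[1,2+2V^2]$, the second derivative of $y\mapsto y^\alpha/\alpha$ lies between $-1$ and $-c_V$, uniformly in $\alpha$. By \eqref{e.exchange},
\[
\cA_\theta\phi\ge c_V\tau^2(1-\tau^2)(X-Y)^2-\beta^2\ge\tau^2|v|^4\big(\tfrac12c_V(1-\delta^2)^2-4\delta^2\big).
\]
This gives \eqref{e.claim2} after decreasing $c_0$.
\end{proof}

Part (a) also shows that the moments in Proposition \ref{p.moments} are finite. This is clear on $\T^3$. On $\R^3$, let $y(t)=\iint f\vv^{k+2}e^{-\eps\brak x}$. Use \eqref{e.local} and (a), and split the transport term at $\vv=1/\eps$. This gives $y'\le Cy+C\eps^{m-k-8}$, with $C$ depending on $\sup_t\|f\|_{L^\infty_m}$ but not on $\eps$. Hence $f\in L^\infty_tL^1_{k+2}$, which justifies all integrations in $x$ below. In particular, mass and energy are conserved, and $f\in C([0,T];L^1_2)$ by Scheff\'e's lemma. From now on, $E$ is an upper bound for $\|\fin\|_{L^1_2}$.

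\subsection{Moment inequalities}
For dyadic $R$ and $r$ and a time interval $I$, define
\begin{gather*}
S_R=\{R\le\vv<2R\},\qquad\rho_R=\int_{S_R}\min\big(f,A\vv^{-\kappa}\big)\dd v,\qquad\cN_R(I)=R^{\bar\gamma}\int_I\!\int_\Omega\rho_R^2\dd x\dd t,\\
F_r(I)=\int_I\!\int_\Omega\Big(|\brak{\Q(f,f),\chi_r}|+r^{-1}|\brak{\Q(f,f),v\chi_r}|\Big)\dd x\dd t .
\end{gather*}
One can think of $\cN_R$ as the number of collisions inside the shell $S_R$, and of $F_r$ as the flux through the speed $r$.

\begin{lemma}\label{l.moment}
Let $I=[t_1,t_2]$, and let $k$ be as in Proposition \ref{p.moments}. Then $\sum_rr^kF_r(I)<\infty$ and
\begin{equation}\label{e.convex}
\|f(t_2)\|_{L^1_k}+c\sum_rr^kF_r(I)\le\|f(t_1)\|_{L^1_k}+C\sum_RR^k\cN_R(I)+C\int_I(\lambda+A)\|f\|_{L^1_k}\dd t .
\end{equation}
In the critical case, for $0<\alpha\le\alpha_0$ and dyadic $r$,
\begin{equation}\label{e.concave}
\iint f(t_1)\phi_{\alpha,r}+cF_r(I)\le\iint f(t_2)\phi_{\alpha,r}+\frac C{\alpha^{1/4}}\sum_R\omega_\alpha\Big(\frac R{\sqrt\alpha\,r}\Big)\cN_R(I)+\frac{C_\alpha E}{r^2}\int_I\lambda\dd t,
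\end{equation}
where only $C_\alpha$ depends on $\alpha$.
\end{lemma}

\begin{proof}
We claim that, for $R'\le R$,
\begin{equation}\label{e.pair}
\begin{split}
R^{-2}\int_{S_R}\int_{S_{R'}}|u|^{\gamma+2}f(v)f(w)\dd w\dd v
&\lesssim\Big(\frac R{R'}\Big)^{1/2}\big(R^{\bar\gamma}\rho_R^2+(R')^{\bar\gamma}\rho_{R'}^2\big)\\
&\quad+\Big(\frac R{R'}\Big)^4\big(\lambda+A\one_{\gamma<-2}\big)\int_{S_R\cup S_{R'}}f\dd v .
\end{split}
\end{equation}
Write $f=f_1+f_2$ with $f_1=\min(f,A\vv^{-\kappa})$, so that $f_2\le\lambda\vv^{-3-\gamma}$. Since $\int_{|u|\le4R}|u|^{\gamma+2}\dd u\lesssim R^{5+\gamma}$, the terms containing $f_2$ are bounded by the second line. For $\gamma\ge-2$, the term $f_1(v)f_1(w)$ contributes at most $CR^\gamma\rho_R\rho_{R'}$. This is bounded by the first line because $\gamma\le1$. For $\gamma<-2$, the region $|u|\ge1$ contributes at most $R^{-2}\rho_R\rho_{R'}$. In the region $|u|<1$ we use $f_1(w)\lesssim AR^2$, which holds because $\kappa\ge-2$ in this case. This proves \eqref{e.pair}.

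Let $\zeta$ be as in Lemma \ref{l.Povzner}(b). By \eqref{e.Taylor}, $|\cA[\zeta(\cdot/r)]|\lesssim|u|^2r^{-2}\one_{r\le\sqrt2|v|}$ for $|w|\le|v|$. Therefore
\[
\sum_rr^kF_r(I)\lesssim\int_I\!\int_\Omega\iint_{|w|\le|v|}|u|^{\gamma+2}\vv^{k-2}f(v)f(w)\dd v\dd w\dd x\dd t<\infty .
\]
The right-hand side is the good term produced by Lemma \ref{l.Povzner}(a). The bad term involves only shells with $\delta R/2\le R'\le R$, so \eqref{e.pair} gives \eqref{e.convex}.

For \eqref{e.concave}, apply Lemma \ref{l.Povzner}(b) at $(v/r,w/r)$. For $v\in S_R$ we have $|v|^{-2}\omega_\alpha(|v|/r)\lesssim R^{-2}\omega_\alpha(R/r)$. Only shells with $c_0\sqrt\alpha R/2\le R'\le R$ occur, and for them
\[
\omega_\alpha(R/r)\lesssim\omega_\alpha\big(R'/(\sqrt\alpha\,r)\big)\le\omega_\alpha\big(R/(\sqrt\alpha\,r)\big).
\]
The sum of $(R/R')^{1/2}$ over either index is $O(\alpha^{-1/4})$. For the term with $\lambda$, use $\omega_\alpha(y)\le y^2$.
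\end{proof}

\subsection{Counting collisions}
The following form of Theorem \ref{t.Serre} is used here and in Section \ref{s.pointwise}; compare \cite{Serre,Wang}.

\begin{lemma}\label{l.Serre}
Let $g\ge0$ with $\vv^2g\in L^1(I\times\R^3\times\R^3)$. Suppose that
\[
(\Sigma_0,\Sigma')\coloneqq\partial_t\int(1,v)\,g\dd v+\sum_i\partial_{x_i}\int v_i\,(1,v)\,g\dd v\in L^1(I\times\R^3).
\]
For $r>0$, let $P=\sup_I\iint g\,(1+|v|/r)$ and $F=\|\Sigma_0\|_{L^1}+r^{-1}\|\Sigma'\|_{L^1}$. Then, for every $h>0$,
\[
\int_I\!\int_{\R^3}\Big(\int\min(g,h)\dd v\Big)^2\dd x\dd t\le Ch^{2/3}\,r\,P^{1/3}(P+F).
\]
\end{lemma}

\begin{proof}
Replacing $g$ by $g(t/r,x,rv)$, we may assume $r=1$. Put $\mathbb A[g]=\int(1,v)\otimes(1,v)\,g\dd v$. At a fixed $(t,x)$, let $\rho>0$ be the mass of $\min(g,h)$ and let $\Theta$ be the covariance matrix of $\min(g,h)/\rho$. By Chebyshev's inequality, half of this mass lies in an ellipsoid of volume $C\sqrt{\det\Theta}$. So $\rho\lesssim h\sqrt{\det\Theta}$, and
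\[
\det\mathbb A[g]\ge\det\mathbb A[\min(g,h)]=\rho^4\det\Theta\gtrsim\rho^6h^{-2}.
\]
Split $I$ into at most $1+F/P$ intervals $J$, each contributing at most $P$ to $F$. The divergence of $\one_J\mathbb A[g]$, including the terms at the endpoints of $J$, has total variation at most $3P$. Theorem \ref{t.Serre} gives $\int_J\int\rho^2\lesssim h^{2/3}P^{4/3}$. Sum over $J$.
\end{proof}

For $R\ge4$, the function $\zeta_R=\chi_{2R}-\chi_{R/4}$ is nonnegative, equals $1$ on $S_R$, and is supported in $\{R/4\le|v|\le4R\}$. Put $\cM_R(t)=\iint f\zeta_R$. Then
\begin{equation}\label{e.mass}
\cM_R\le16ER^{-2},\qquad\sup_I\cM_R\le\inf_I\cM_R+F_{R/4}(I)+F_{2R}(I).
\end{equation}

\begin{lemma}\label{l.count}
For $R\ge4$,
\begin{equation}\label{e.shell}
\cN_R(I)\lesssim A^{2/3}R^{\bar\gamma+1-2\kappa/3}\big(\sup_I\cM_R\big)^{1/3}\Big(\inf_I\cM_R+F_{R/4}(I)+F_{2R}(I)+\one_{\Omega=\T^3}R\int_I\cM_R\dd t\Big).
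\end{equation}
The exponent of $R$ equals $2/3$, $1/3$, and $-1/3$ in the three cases of \eqref{e.kappa}. In the critical case, we also have $\cN_R(I)\lesssim A^{2/3}E^{4/3}$ for all $R$, and, for $R\ge4r$,
\begin{equation}\label{e.far}
\cN_R(I)\lesssim A^{2/3}\Big(\frac rR\Big)^{1/3}(r^2P_r)^{1/3}\big(P_r+F_r(I)\big),\qquad P_r=\sup_I\iint_{|v|\ge r}f\,\frac{|v|}r .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l.Serre} with $h=CAR^{-\kappa}$. For \eqref{e.shell} on $\R^3$, take $g=f\zeta_R$ and $r=R$, and use \eqref{e.mass}. On $\T^3$, multiply the periodic extension of this $g$ by a compactly supported function of $x$ that equals $1$ on a period cell. Its gradient produces the last term of \eqref{e.shell}.

In the critical case, $R^\gamma h^{2/3}\approx A^{2/3}R^{-1/3}$. The choice $g=f$, $r=1$ has $F=0$ and gives the uniform bound. The choice $g=f(1-\chi_r)$ has $F=F_r(I)$, because collisions conserve mass and momentum, and it gives \eqref{e.far}.
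\end{proof}

\section{Propagation of moments}\label{s.moments}

\subsection{Energy does not escape to infinite velocity}
In the critical case, the factor in front of \eqref{e.shell} is small only if the shell carries little energy. Put $E_r(t)=\iint_{|v|>r}f|v|^2$.

\begin{proposition}\label{p.energy}
Consider the critical case. For each $\eps>0$ there is $\eta=\eta(\eps,A,E,\Q)>0$ such that the following holds. If $\Lambda\le\eta$ and $E_{r_0}(0)\le\eta$, then $\sup_{t\le T}E_{r_*}(t)\le\eps$ for some $r_*$ depending only on $r_0$, $\eta$, and $E$.
\end{proposition}

\begin{proof}
Constants may depend on $A$ and $E$. We will choose a small $\eps_0$, then a large dyadic $L$, and then a small $\eta\le L^{-6}$.

\smallskip\noindent\textbf{Step 1: a range of speeds with little energy.}
The function $e(r)=\max_{t\le T}E_r(t)$ is nonincreasing and at most $E$. Let $r_1$ be the least dyadic number above $\max(r_0,1/\eta)$, and let $r_{j+1}=r_j^5$. For some $j\le1+E/\eta$, we have $e(r_j)-e(r_{j+1})\le\eta$. Put
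\[
r_-=r_j,\qquad R_1=r_-^4,\qquad r_+=r_-^5 .
\]
We will show that $e(r_+)\le\eps$. Choose $t_2$ with $E_{r_+}(t_2)=e(r_+)$. Then $E_{r_-}(t)\le E_{r_+}(t_2)+\eta$ for all $t$, so by conservation of energy
\begin{equation}\label{e.window}
\iint_{|v|\le r_+}f(t_2)|v|^2\le\iint_{|v|\le r_-}f(t)|v|^2+\eta\qquad\text{for all }t .
\end{equation}
In particular, the energy of $f(t_2)$ in $\{r_-<|v|\le r_+\}$ is at most $\eta$. Define
\[
\Psi_0(r)=r_-^3r^{-3}+\eta r^{-2},\qquad\Psi(r)=\Psi_0(r)+R_1^{-2}(R_1/r)^{1/3}.
\]
Since $r_-^3\le\eta R_1$ and $\eta\le L^{-6}$, we have $R_1/L^2\ge4r_-$ and
\begin{equation}\label{e.Psi}
\Psi(r)\le3R_1^{-2}(R_1/r)^{1/3}\qquad\text{for }r\ge R_1/L^2 .
\end{equation}
For $r_-\le r\le4R_1$, the bounds \eqref{e.phi} and $r/r_+\le4\eta$ give
\begin{equation}\label{e.compare}
\begin{split}
r^{-2}\iint_{|v|\le r_-}f(t)|v|^2&\le\iint_{|v|\le r_-}f(t)\phi_{\alpha,r}+C\Psi_0(r),\\
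\iint f(t_2)\phi_{\alpha,r}&\le r^{-2}\iint_{|v|\le r_+}f(t_2)|v|^2+C\Psi_0(r).
\end{split}
\end{equation}

We now run a continuity argument backward in time. The function
\[
W(t)=\iint_{|v|>r_-}f(t)\min\big(|v|^2,R_1|v|\big)
\]
is continuous, and $W(t_2)\le\eta+ER_1/r_+\le C\eta<\eps_0$. Let $I=[t_1,t_2]$ be the largest interval ending at $t_2$ on which $W\le\eps_0$. Our aim is to show that $t_1=0$. Write $\cN_R=\cN_R(I)$ and $F_r=F_r(I)$. Apply \eqref{e.concave} on $[t,t_2]$ for each $t\in I$. By \eqref{e.window} and \eqref{e.compare}, the speeds below $r_-$ cancel, and we obtain, for dyadic $r\in[r_-,4R_1]$,
\begin{equation}\label{e.key}
\sup_{t\in I}\iint_{|v|>r_-}f(t)\phi_{\alpha,r}+F_r\le\frac C{\alpha^{1/4}}\sum_R\omega_\alpha\Big(\frac R{\sqrt\alpha\,r}\Big)\cN_R+C_\alpha\Psi_0(r).
\end{equation}

\smallskip\noindent\textbf{Step 2: a bound on the fluxes.}
Let $\Gamma$ be the maximum of $F_r/\Psi(r)$ over dyadic $r\in[r_-,4R_1]$. We claim that
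\begin{equation}\label{e.NPsi}
\cN_R\le C\big(1+\eps_0^{1/3}\Gamma\big)\Psi(R)\qquad\text{for all }R .
\end{equation}
If $R<4r_-$, then $\cN_R\le C\le C\Psi(R)$ by Lemma \ref{l.count}. If $4r_-\le R\le2R_1$, then $R^2\cM_R\le CW\le C\eps_0$ on $I$, and $R^2\cM_R(t_2)\le C\eta$. So \eqref{e.NPsi} follows from \eqref{e.shell}. If $R\ge4R_1$, use \eqref{e.far} with $r=R_1$, noting that $R_1^2P_{R_1}\le\eps_0$ and $F_{R_1}\le3\Gamma R_1^{-2}$.

The exponents $3$, $2$, and $1/3$ in $\Psi$ lie strictly between $2\alpha_0$ and $4$, so
\begin{equation}\label{e.sum}
\sum_R\omega_{\alpha_0}\Big(\frac R{\sqrt{\alpha_0}\,r}\Big)\Psi(R)\le C\Psi(r).
\end{equation}
Thus \eqref{e.key} with $\alpha=\alpha_0$ gives $\Gamma\le C+C\eps_0^{1/3}\Gamma$. We fix $\eps_0$ so that the last term can be absorbed. Then $\Gamma\le C$, and $\cN_R\le C\Psi(R)$ for all $R$.

This bound improves itself. For $R_1/L^2\le R\le R_1$, \eqref{e.mass} now gives $\sup_I\cM_R\le C\Psi(R)$. By \eqref{e.shell} and \eqref{e.Psi},
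\begin{equation}\label{e.improved}
\cN_R\le CR^{2/3}\Psi(R)^{4/3}\le CR_1^{-2}(R/R_1)^{2/9}\qquad\text{for }R_1/L^2\le R\le R_1 .
\end{equation}

\smallskip\noindent\textbf{Step 3: a nearly logarithmic weight.}
Take $r=R_1/L$ and $\alpha=1/\log L\le\alpha_0$ in \eqref{e.key}. Since $(L/\sqrt\alpha)^{2\alpha}\le C$,
\[
\omega_\alpha\Big(\frac R{\sqrt\alpha\,r}\Big)\le\min\Big\{C\Big(\frac R{R_1}\Big)^{2\alpha},\ \alpha^{-2}\Big(\frac{LR}{R_1}\Big)^4\Big\}.
\]
For $R\ge R_1/L^2$ we use the first bound, together with \eqref{e.improved} if $R\le R_1$, and with \eqref{e.Psi} and $2\alpha\le1/4$ if $R>R_1$. For $R<R_1/L^2$ we use the second bound, and these terms add up to at most $C\alpha^{-2}L^{-4}\Psi(R_1/L^2)\le CR_1^{-2}$. So the sum in \eqref{e.key} is at most $CR_1^{-2}$, with $C$ independent of $L$. Also $C_\alpha\Psi_0(r)\le2C_\alpha\eta L^3R_1^{-2}\le R_1^{-2}$ if $\eta$ is small.

On the other hand, \eqref{e.phi} and the concavity of the logarithm give $\phi_{\alpha,r}\ge2\log L\cdot\min(|v|^2/R_1^2,1)$. Therefore
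\[
\iint_{|v|>r_-}f(t)\min\big(|v|^2,R_1^2\big)\le C(\log L)^{-3/4}\qquad\text{for }t\in I .
\]
By the Cauchy--Schwarz inequality, $W\le C(\log L)^{-3/8}$ on $I$. For large $L$ this is less than $\eps_0$, and so $t_1=0$.

\smallskip\noindent\textbf{Step 4: conclusion.}
Apply \eqref{e.concave} on $I=[0,t_2]$, with $\alpha=\alpha_0$ and $r=R_1/L$. By Step 2, \eqref{e.sum}, and \eqref{e.compare},
\[
\iint_{|v|\le r_-}\fin|v|^2\le\iint_{|v|\le r_+}f(t_2)|v|^2+Cr^2\Psi(r).
\]
Conservation of energy and \eqref{e.Psi} now give $e(r_+)\le E_{r_-}(0)+CL^{-5/3}\le\eta+CL^{-5/3}$. This is at most $\eps$ if $L$ is large and $\eta$ is small.
\end{proof}

\subsection{Closing the moment estimate}

\begin{proof}[Proof of Proposition \ref{p.moments}]
Let $\eps_1>0$ be small, depending only on $k$ and $\Q$. We first find $R_0\ge4$, depending only on the allowed quantities, such that for $R\ge R_0$ and $I=[0,t]$,
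\begin{equation}\label{e.small}
\cN_R(I)\le\eps_1\big(\cM_R(0)+F_{R/4}(I)+F_{2R}(I)\big)+CA^{2/3}E^{1/3}\int_I\cM_R\dd t' .
\end{equation}
In the second and third cases of \eqref{e.kappa}, this follows from \eqref{e.shell} and \eqref{e.mass}. Indeed, the factor in front is at most $CA^{2/3}E^{1/3}$ times $R^{-1/3}$ and $R^{-1}$, respectively.

In the critical case, choose $\eps$ with $CA^{2/3}\eps^{1/3}\le\eps_1$, and let $\eta$ be given by Proposition \ref{p.energy}. We can split $[0,T]$ into at most $1+\Lambda/\eta$ intervals on which $\int\lambda\le\eta$ and treat them in turn, since $E$ does not change. So we may assume $\Lambda\le\eta$. The bound on $\|\fin\|_{L^1_k}$ provides $r_0$. Then $R^2\cM_R\le16\eps$ for $R\ge4r_*$, and \eqref{e.small} follows from \eqref{e.shell}.

For $R<R_0$, we have $\cN_R(I)\le C(R_0)AET$, because $\rho_R\le C(R_0)A$. Insert these bounds into \eqref{e.convex}. For small $\eps_1$ the fluxes are absorbed on the left, and we obtain
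\[
\|f(t)\|_{L^1_k}\le C+C\int_0^t(1+\lambda)\|f\|_{L^1_k}\dd t',
\]
with $C$ depending only on the allowed quantities. Gr\"onwall's inequality completes the proof.
\end{proof}

\section{From moments to pointwise decay}\label{s.pointwise}

We prove Proposition \ref{p.tail}. The exponents $C$ and $\vartheta\in(0,1/4]$ below depend only on $\Q$, and not on $N$. Since $K$ is large, constant factors are absorbed into $K^C$.

\subsection{The Landau and non-cutoff Boltzmann equations}

\begin{lemma}\label{l.DG}
Let $\Q$ be the Landau operator or a non-cutoff Boltzmann operator. Assume \eqref{e.tailhyp} with $R\ge1$ and $K\ge\max(K_0,T)$, where $N$ and $K_0$ are large depending on $\Q$. Let $\Lambda_0=0$ if $\gamma>-3$, and $\Lambda_0=8\pi\sup_{|v|\ge R}f$ if $\gamma=-3$. Then
\[
e^{-\Lambda_0t}f(t,x,v)\le\sup_{|w|\ge R}\fin(\cdot,w)+\frac1K\qquad\text{for }|v|\ge R+\frac1K .
\]
\end{lemma}

\begin{proof}
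Put $\tilde f=e^{-\Lambda_0t}f$. Let $\cL=\Q(f,\cdot)$ if $\gamma>-3$, and $\cL=\bar a:D_v^2$ if $\gamma=-3$. Then $(\partial_t+v\cdot\nabla_x)\tilde f\le\cL\tilde f$ for $|v|\ge R$. Choose $\psi(v)\ge0$ with $\psi=K$ on $B_R$, $\psi=0$ outside $B_{R+1/K}$, and $\|\psi\|_{C^2}\lesssim K^3$. Define
\[
\ell_j=\sup_{|w|\ge R}\fin+\psi(v)+\frac{2-2^{-j}}{4K}+\frac t{2K^2},\qquad g_j=(\tilde f-\ell_j)_+,
\]
\[
\mu_j(t,x)=\big|\{v:g_j>0\}\big|,\qquad U_j=\int_0^T\!\!\int_\Omega\mu_j\dd x\dd t .
\]
It suffices to show that $U_j\to0$. By \eqref{e.tailhyp}, $U_0\le4K^{2-N}$, $g_j\le K$, and $g_j$ is supported in $\{R\le|v|\le K\}$. Moreover, $g_j=0$ at $t=0$, and
\begin{equation}\label{e.gj}
(\partial_t+v\cdot\nabla_x)g_j^2\le2g_j\Big(\cL\tilde f-\frac1{2K^2}\Big),\qquad\mu_{j+1}\le(2^{j+3}K)^2\int g_j^2\dd v .
\end{equation}
In Steps 1 and 2 we fix $(t,x)$ and write $\varrho=\int f\dd v\lesssim K$.

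\smallskip\noindent\textbf{Step 1: an energy inequality in $v$.}
Let $a\in\{\gamma,\gamma+1,\gamma+2\}$ with $a>-3$. For small $\vartheta$, H\"older's inequality gives
\begin{equation}\label{e.coeff}
\big(|\cdot|^a*f\big)(v)\le\varrho^\vartheta\big(|\cdot|^{a/(1-\vartheta)}*f\big)^{1-\vartheta}(v)\le K^C\varrho^\vartheta\qquad\text{for }|v|\le K .
\end{equation}
In particular, $|\cL\ell_j|\le K^C\varrho^\vartheta$ on $B_K$; for Boltzmann, use \eqref{e.QC2}. Let $\phi$ be one of the nonnegative functions $1$ and $2K+v_i\chi_K$. We claim that
\begin{equation}\label{e.energy}
\int\phi\,g_j\,\cL\tilde f\dd v\le K^C\varrho^\vartheta\int g_j\dd v-\mathcal D_j,
\end{equation}
where, for Landau and Boltzmann respectively,
\[
\mathcal D_j=\int\phi\,\bar a\nabla g_j\cdot\nabla g_j\dd v,\qquad
\mathcal D_j=\iint\phi(v)g_j(v)\,\cK(v,v')\,(\ell_j-f)_+(v')\dd v'\dd v .
\]
For Landau, two integrations by parts give
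\[
\int\phi g_j\,\bar a:D^2(\tilde f-\ell_j)=-\mathcal D_j+\frac12\int g_j^2\big(\bar a:D^2\phi+2\,{\rm div}\,\bar a\cdot\nabla\phi-\bar c\,\phi\big).
\]
As $\bar c\ge0$ and $g_j\le K$, \eqref{e.energy} follows from \eqref{e.coeff}.

For Boltzmann, suppose first that $b$ is integrable. Write $f-\ell_j=g_j-(\ell_j-f)_+$, and use $2g_j(v)g_j(v')\le g_j(v)^2+g_j(v')^2$ and the cancellation identity. This yields
\[
g_j\,\Q(f,f-\ell_j)\le\tfrac12\Q(f,g_j^2)+\tfrac12C_b\big(|\cdot|^\gamma*f\big)g_j^2-g_j\int\cK(v,v')(\ell_j-f)_+(v')\dd v' .
\]
Next, $\int\phi\,\Q(f,g_j^2)=\iiint|u|^\gamma b\,f(w)g_j(v)^2(\phi(v')-\phi(v))$. By Taylor's formula, $|\int b\,(\phi(v')-\phi(v))\dd\sigma|\lesssim|u|+|u|^2$. So \eqref{e.energy} follows from \eqref{e.coeff}. The constants depend on $b$ only through an upper bound for $|\nu|$, and the general case follows by truncating $b$ near $\theta=0$.

\smallskip\noindent\textbf{Step 2: either the source is negligible or there is diffusion.}
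We claim that, for $j\ge1$,
\begin{equation}\label{e.dichotomy}
\int g_j\Big(\cL\tilde f-\frac1{2K^2}\Big)\dd v\le(2^jK)^C\mu_{j-1}^{5/3}.
\end{equation}
Take $\phi=1$ in \eqref{e.energy}. The left-hand side of \eqref{e.dichotomy} is nonpositive unless $\varrho\ge K^{-C}$, which we now assume. Let $|v|\le K$ and $\Xi\ge2K$. The mass of $f$ outside $B_\Xi(v)$ is $O(K\Xi^{-7})$. The mass inside $B_\Xi(v)$ and within distance $\Xi^{-2}$ of a given line through $v$ is $O(K\Xi^{-3})$. We fix $\Xi=K^C$ so that these two regions together carry at most $\varrho/2$.

For Landau, $\bar a(v)e\cdot e=\int|u|^\gamma|u\times e|^2f(w)\dd w\ge K^{-C}$ for every unit vector $e$. By H\"older's and Sobolev's inequalities, $\int g_j\lesssim\mu_j^{5/6}\|\nabla g_j\|_{L^2}$. So the right-hand side of \eqref{e.energy} is at most $K^C\mu_j^{5/3}$, and \eqref{e.dichotomy} follows.

For Boltzmann, we use a cone of nondegeneracy as in \cite{Silvestre}. By \eqref{e.kernel}, for $|h|\le\Xi^{-3}$,
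\[
\cK(v,v+h)\gtrsim|h|^{-3-2s}J(\hat h),\qquad J(e)=\int_{z\perp e,\ \Xi^{-2}\le|z|\le\Xi}f(v+z)|z|^{\gamma+1+2s}\dd z .
\]
We have $J\le K^C$ and
\[
\int_{\Sp^2}J(e)\dd e=2\pi\int_{\Xi^{-2}\le|z|\le\Xi}f(v+z)|z|^{\gamma+2s}\dd z\ge K^{-C}.
\]
So $J\ge K^{-C}$ on a set of directions of measure at least $K^{-C}$. Hence there is $C_1$ such that, for every $\eps\le\Xi^{-3}$, we have $\cK(v,\cdot)\ge K^{-C_1}\eps^{-3-2s}$ on a set of measure at least $2K^{-C_1}\eps^3$. Where $g_{j-1}=0$, we have $\ell_j-f\ge2^{-j-2}/K$. Thus, if $\mu_{j-1}\le K^{-C_1}\eps^3$,
\[
\mathcal D_j\ge2^{-j-2}K^{-2C_1-1}\eps^{-2s}\int g_j\dd v .
\]
Take $\eps=(2^jK)^{-C_2}$ with $C_2$ large. Then the right-hand side of \eqref{e.energy} is nonpositive. If instead $\mu_{j-1}>K^{-C_1}\eps^3$, it is at most $K^C\mu_{j-1}\le(2^jK)^C\mu_{j-1}^{5/3}$. This proves \eqref{e.dichotomy}.

\smallskip\noindent\textbf{Step 3: gain of integrability.}
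For $\phi$ as in Step 1, \eqref{e.gj} and \eqref{e.energy} give
\[
\Sigma_\phi\coloneqq\partial_t\int\phi g_j^2\dd v+\nabla_x\cdot\int v\,\phi g_j^2\dd v\le K^C\mu_j .
\]
The integral of $\Sigma_\phi$ over $[0,t]\times\Omega$ equals $\iint\phi g_j(t)^2\ge0$. Therefore
\[
\sup_t\iint\phi g_j^2+\|\Sigma_\phi\|_{L^1}\le K^CU_j .
\]
On the support of $g_j$, the functions $\phi$ span the affine functions. We apply Lemma \ref{l.Serre} to $g_j^2$, with $h=K^2$ and $r=K$. On the torus we first multiply by a cutoff in $x$, which adds at most $K^CU_j$ to $F$. With \eqref{e.gj}, we obtain
\begin{equation}\label{e.gain}
\int_0^T\!\!\int_\Omega\mu_{j+1}^2\le(2^jK)^CU_j^{4/3}.
\end{equation}

\smallskip\noindent\textbf{Step 4: iteration.}
By \eqref{e.gj}, \eqref{e.dichotomy}, H\"older's inequality, and \eqref{e.gain},
\[
U_{j+3}\le(2^jK)^C\sup_t\iint g_{j+2}^2\le(2^jK)^C\int_0^T\!\!\int_\Omega\mu_{j+1}^{5/3}
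\le(2^jK)^CU_{j+1}^{1/3}\Big(\int_0^T\!\!\int_\Omega\mu_{j+1}^2\Big)^{2/3}\le(2^jK)^CU_j^{11/9}.
\]
Since $11/9>1$ and $U_0\le4K^{2-N}$, it follows that $U_j\to0$ if $N$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.tail} for the Landau and non-cutoff operators]
After multiplying $N$ by $4$, we may apply Lemma \ref{l.DG} with $K^4$ in place of $K$, with any radius at least $R$, and on any subinterval of $[0,T]$. If $\gamma>-3$, this gives $f\le K^{-N}+K^{-4}\le1/K$ for $|v|\ge2R$.

If $\gamma=-3$, divide $[0,T]$ into $M=\lceil8\pi K^2\rceil$ intervals $[t_i,t_{i+1}]$ of length $T/M\le(8\pi K)^{-1}$. Put $R^{(i)}=R+2iK^{-4}\le2R$, and let $y_i$ be the supremum of $f$ over $t\le t_i$ and $|v|\ge R^{(i)}$. Since $f\le K$, the lemma shows that $f\le e(y_i+K^{-4})$ on $[t_i,t_{i+1}]$ for $|v|\ge R^{(i)}+K^{-4}$. We apply it again, with this radius and the resulting smaller $\Lambda_0$, to get
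\[
y_{i+1}\le\exp\big(8\pi e\,(y_i+K^{-4})\,T/M\big)\,(y_i+K^{-4}).
\]
As long as $y_i+K^{-4}\le(8\pi eK)^{-1}$, the product of the exponential factors is at most $e^{T/K}\le e$, and so $y_{i+1}\le e(y_0+MK^{-4})\le CK^{-2}$. For large $K$ this closes the induction, and $y_M\le1/K$.
\end{proof}

\subsection{The cutoff Boltzmann equation}

\begin{proof}[Proof of Proposition \ref{p.tail} for cutoff operators]
Let $\Q^+$ be the gain term, and put $\varrho_r(t,x)=\int_{|v|\ge r}f\dd v$. We claim that
\begin{equation}\label{e.Qplus}
\Q^+(f,f)(v)\le K^C\vv\,\varrho_r^\vartheta\qquad\text{for }|v|\ge\sqrt2\,r .
\end{equation}
By H\"older's inequality,
\[
\Q^+(f,f)\le\Big(\iint|u|^\gamma b^qf(v')f(w')\dd\sigma\dd w\Big)^{1/q}\Big(\iint|u|^\gamma f(v')f(w')\dd\sigma\dd w\Big)^{1-1/q}.
\]
The first integral is at most $CK^2\vv$, by \eqref{e.regular}. In the second, one of $|v'|$ and $|w'|$ is at least $r$. By the symmetry $\sigma\mapsto-\sigma$, we may assume that it is $|v'|$, at the cost of a factor $2$. Use \eqref{e.kernel} with $b\equiv1$ and the inequality $|h|^2+|z|^2\ge|h||z|$. As $(\gamma-1)/2\in(-2,0]$, the second integral is at most
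\[
CK\int_{|v'|\ge r}f(v')\,|v-v'|^{(\gamma-3)/2}\dd v' .
\]
Since $(\gamma-3)/2\in(-3,-1]$, another use of H\"older's inequality proves \eqref{e.Qplus}.

Integrating \eqref{e.kinetic} along characteristics and dropping the loss term, we obtain
\begin{equation}\label{e.Duhamel}
f(t,x,v)\le K^{-N}+K^C\vv\int_0^t\varrho_r^\vartheta(t-t',x-t'v)\dd t'\qquad\text{for }r\ge R,\ |v|\ge\sqrt2\,r .
\end{equation}
Let $\Xi\ge K$. On either domain, a change of variables and \eqref{e.tailhyp} give
\[
\int_{|v|\le\Xi}\varrho_R(t-t',x-t'v)\dd v\lesssim\big((t')^{-3}+\Xi^3\big)K^{-N}.
\]
Integrate \eqref{e.Duhamel} with $r=R$ over $\sqrt2R\le|v|\le\Xi$, using H\"older's inequality and $3\vartheta<1$. For $|v|>\Xi$, use $f\le K\vv^{-10}$. The result is
\[
\varrho_{\sqrt2R}(t,x)\le CK\Xi^{-7}+\Xi^CK^{-N\vartheta}.
\]
Given $N'\ge1$, take $\Xi=K^{N'}$ and then $N$ large, so that $\varrho_{\sqrt2R}\le K^{-N'}$ everywhere. Now \eqref{e.Duhamel} with $r=\sqrt2R$ gives $f\le K^{-N}+K^{C-N'\vartheta}$ for $2R\le|v|\le K$. This is at most $1/K$ if $N'$ is large. For $|v|>K$, the conclusion follows directly from \eqref{e.tailhyp}.
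\end{proof}

\section{Deriving Corollary \ref{c.Lp} and Theorem \ref{t.continuation}}\label{s.continuation}

\begin{proof}[Proof of Corollary \ref{c.Lp}]
Let $y(t)=\|f(t)\|_{L^\infty_{\kappa_p}}$. If $p=\infty$, take $A=\|y\|_{L^\infty}$, so that $\Lambda=0$. If $p<\infty$, Young's inequality gives
\[
f\le\big(y^p\vv^{-3-\gamma}\big)^{1/p}\big(\vv^{-\kappa}\big)^{1-1/p}\le y^p\vv^{-3-\gamma}+\vv^{-\kappa}.
\]
So Theorem \ref{t.main} applies with $A=1$ and $\Lambda\le\|y\|_{L^p}^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.continuation}]
Take $m\ge\max(m_*,k_0+7)+1$, and suppose that one of the norms is finite. Corollary \ref{c.Lp}, applied with $m-1$ on each $[0,T]\subset[0,T^*)$, bounds $\|f(t)\|_{L^\infty_{m-1}}$ uniformly for $t<T^*$. By Theorem \ref{t.local}, the solution continues past $T^*$, a contradiction. The last assertion is the case $p=\infty$, since $\kappa\le0$ in the stated ranges.
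\end{proof}

\end{document}
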